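\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{result}{Result}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OA}{\operatorname{OA}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Nonexistence of some extremal generalized quadrangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is known that a generalized quadrangle of order $(s,t)$ with $s>1$ satisfies $t\leq s^2$. Quadrangles attaining this bound are called \emph{extremal}. They exist whenever $s$ is a prime power, and the classical feasibility conditions exclude no value of $s$.

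We prove that there is no generalized quadrangle of order $(q,q^2)$ with $q\equiv 6\pmod 8$. In particular, this settles the smallest open case, $(6,36)$. As a corollary, an infinite family of feasible parameters of strongly regular graphs is ruled out, starting with $(1519,222,5,37)$.

The proof rests on a new necessary condition for orthogonal arrays of strength $3$ whose Hamming distances are all even. We obtain it by extending a triple counting argument of Gavrilyuk and Suda from the rows of an array to the words of a dual binary code.
\end{abstract}

\maketitle

\section{Introduction}

Generalized polygons were introduced by Tits \cite{T} as a common framework for projective planes and the geometries of the other groups of Lie type of rank two. A \textbf{generalized quadrangle} of \textbf{order} $(s,t)$ is a finite system of points and lines with the following properties. Every line has $s+1$ points, every point is on $t+1$ lines, two points are on at most one line, and a point outside a line is collinear with exactly one point of that line. Interchanging points and lines gives a quadrangle of order $(t,s)$.

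A basic open problem in Finite Geometry is to determine which orders occur. For $s,t>1$, the known orders are $(q,q)$, $(q,q^2)$, $(q^2,q^3)$, $(q-1,q+1)$ and their reverses, where $q$ is a prime power. The classical necessary conditions are as follows, see \cite[Section~1.2]{PT}; the second is due to Higman \cite{Hi}.

\begin{result}\label{res:feasible}
A generalized quadrangle of order $(s,t)$ with $s,t>1$ satisfies the following conditions, and those with $s$ and $t$ interchanged.
\begin{itemize}
\item[$(1)$] $s+t$ divides $st(s+1)(t+1)$.
\item[$(2)$] $t\leq s^2$.
\item[$(3)$] If $t\neq s^2$, then $t\leq s^2-s$.
\end{itemize}
\end{result}

These conditions are not sufficient, since there is no quadrangle of order $(3,6)$ \cite[Section~6.2]{PT}. For projective planes, the Bruck--Ryser theorem \cite{BR} excludes infinitely many orders. We know of no earlier theorem that excludes infinitely many of the pairs allowed by Result~\ref{res:feasible}.

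A quadrangle of order $(q,q^2)$ with $q>1$ is said to be \textbf{extremal}. The pair $(q,q^2)$ satisfies Result~\ref{res:feasible} for every integer $q>1$. Restrictions on $q$ have been obtained under additional hypotheses, as summarized below.

\begin{result}\label{res:extremal}
Let $q>1$ be an integer.
\begin{itemize}
\item[$(1)$] If $q$ is a prime power, then an elliptic quadric in $\mathrm{PG}(5,q)$ is a generalized quadrangle of order $(q,q^2)$ \cite[Section~3.1]{PT}.
\item[$(2)$] If a generalized quadrangle of order $(q,q^2)$ has a $3$-regular point \cite[Section~5.3]{PT}, or is an elation quadrangle \cite{F}, then $q$ is a prime power.
\end{itemize}
\end{result}

Thus the first undecided extremal order is $(6,36)$. Our main result (Theorem~\ref{thm:main}) states that
\begin{center}
\emph{there is no generalized quadrangle of order $(q,q^2)$ with $q\equiv 6\pmod 8$.}
\end{center}
No symmetry or regularity is assumed. It follows (Corollary~\ref{cor:graphs}) that the corresponding strongly regular graphs do not exist, and that the Levenshtein bound for the corresponding spherical codes is not attained.

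Our starting point is the work of Gavrilyuk and Suda \cite{GS} on extremal orthogonal arrays, which continues \cite{GSV}. They refine the distance relations of an array by means of its contractions, and test the resulting triple intersection numbers for integrality. In this way they show that a tight array of strength $3$ with $q+2$ columns and $q>2$ symbols has $q\equiv 0\pmod 4$. A point of an extremal quadrangle also determines an array of strength $3$ with two distances, but this array is not tight. For $q=6$, it is one of the undecided entries of \cite[Table~1]{GS}.

Our second result (Theorem~\ref{thm:OA}), from which the main one is deduced, is a congruence for arrays of strength $3$ with even distances. The new step is to count triples with respect to arbitrary words of a dual binary code, rather than with respect to rows. Integrality of these counts forces the code to be self-dual, and a Gauss sum then restricts its length.

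Two further ingredients come from elsewhere. Substituting vectors of a dual lattice into the moment identities of a design is the method of Bannai, Munemasa and Venkov \cite{BMV} for tight spherical designs, see also \cite{NV}. The final step is the one by which a doubly even self-dual code excludes projective planes of order $6$ modulo $8$ \cite{AM,MST}; Calderbank \cite{Ca} used related arguments for quasi-symmetric designs. For a plane, self-duality comes from the determinant of a square incidence matrix. Our incidence matrix is far from square, and the triple count takes the place of the determinant.

Section~\ref{sect:prelim} collects the facts we need on quadrangles, arrays and codes. In Section~\ref{sect:even}, we prove the congruence for orthogonal arrays. In Section~\ref{sect:GQ}, we apply it to extremal quadrangles and indicate the cases that remain open. The appendix contains the known passage from graphs and spherical codes to quadrangles.

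\section{Preliminaries}\label{sect:prelim}

The material of this section is standard. We include the short proofs of the two lemmas.

\subsection{Generalized quadrangles}\label{subsect:GQ}
Two distinct points of a quadrangle are \textbf{neighbors} if they are collinear. The following facts are immediate from the axioms, see \cite[Chapter~1]{PT}. A quadrangle of order $(s,t)$ has $(s+1)(st+1)$ points, each with $s(t+1)$ neighbors. The common neighbors of two collinear points are the other points of their line. Two noncollinear points have exactly $t+1$ common neighbors, and these are pairwise noncollinear.

A \textbf{triad} is a set of three pairwise noncollinear points.

\begin{lemma}{\rm (\cite{BS,Cam})}\label{lem:triad}
In a generalized quadrangle of order $(q,q^2)$ with $q>1$, the points of a triad have exactly $q+1$ common neighbors.
\end{lemma}

\begin{proof}
Fix noncollinear points $x,y$, and let $U$ be the set of their $q^2+1$ common neighbors. Let $W$ be the set of points $w$ such that $\{x,y,w\}$ is a triad. Then
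\[
|W|=(q+1)(q^3+1)-2-2q(q^2+1)+(q^2+1)=q(q-1)(q^2+1).
\]
For $w\in W$, let $m_w$ be the number of neighbors of $w$ in $U$. The neighbors in $W$ of a point $u\in U$ are its $q(q^2-1)$ neighbors outside the lines $ux$ and $uy$. Two points of $U$ have $q^2-1$ common neighbors besides $x$ and $y$, and all of them lie in $W$. Hence
\begin{align*}
\sum_{w\in W}m_w&=(q^2+1)q(q^2-1)=(q+1)|W|,\\
\sum_{w\in W}m_w(m_w-1)&=(q^2+1)q^2(q^2-1)=q(q+1)|W|.
\end{align*}
It follows that $\sum_{w\in W}(m_w-q-1)^2=0$.
\end{proof}

\subsection{Orthogonal arrays}
Write $[q]=\{1,\ldots,q\}$, and let $n\geq 3$. An \textbf{orthogonal array} $\OA(N,n,q,3)$ of strength $3$ is a list $C$ of $N>0$ words of $[q]^n$, called \textbf{rows}, such that any three columns show each element of $[q]^3$ exactly $N/q^3$ times. Thus the symbols of a uniformly random row in any three columns are independent and uniformly distributed. A \textbf{contraction} of $C$ consists of the rows with a given symbol in a given column, with that column deleted.

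Let $\partial(x,y)$ denote the Hamming distance. We call $C$ \textbf{even} if $\partial(x,y)$ is even for all rows $x,y$.

\subsection{Binary codes}
A \textbf{code} of length $\ell$ is a subspace $D$ of $\F_2^\ell$. Its dual $D^\perp$ is taken with respect to the standard product $u\cdot u'$, and $\dim D+\dim D^\perp=\ell$. The code is \textbf{self-orthogonal} if $D\subseteq D^\perp$, and \textbf{doubly even} if the weight $\wt(u)$ of every $u\in D$ is divisible by $4$. Comparing supports shows that
\begin{equation}\label{eq:wt}
\wt(u+u')\equiv \wt(u)+\wt(u')\pmod 4\qquad\text{whenever }u\cdot u'=0.
\end{equation}
In particular, pairwise orthogonal words with weights divisible by $4$ span a doubly even self-orthogonal code. We write $\ii=\sqrt{-1}$.

\begin{lemma}\label{lem:gauss}
If $D$ is a doubly even code of length $\ell$, then
\[
\sum_{u\in D^\perp}\ii^{\wt(u)}=(1+\ii)^{\ell}.
\]
\end{lemma}

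\begin{proof}
The average of $(-1)^{u\cdot w}$ over $w\in D$ is $1$ if $u\in D^\perp$, and $0$ otherwise. So the sum in question equals
\[
\frac{1}{|D|}\sum_{w\in D}\ \sum_{u\in\F_2^\ell}(-1)^{u\cdot w}\,\ii^{\wt(u)}
=\frac{1}{|D|}\sum_{w\in D}(1+\ii)^{\ell-\wt(w)}(1-\ii)^{\wt(w)}.
\]
Since $(1-\ii)^4=(1+\ii)^4$, each term of the last sum is $(1+\ii)^\ell$.
\end{proof}

\section{Even orthogonal arrays of strength $3$}\label{sect:even}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:OA}
Let $C$ be an even $\OA(N,n,q,3)$ with $q\geq 3$.
\begin{enumerate}
\item The integer $N/q$ is divisible by $8$.
\item If $q\equiv 2\pmod 4$ and $N$ is not divisible by $32$, then
\[
n(q-2)\equiv 0\pmod 8.
\]
\end{enumerate}
\end{theorem}

Only part (2) is needed for quadrangles. We prove part (1) first, as it shows the counting in its simplest form.

\subsection{Counting triples}
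Let $C$ be an $\OA(N,n,q,3)$, and set
\[
M=N/q,\qquad \Omega=[n]\times[q].
\]
The sets $\{j\}\times[q]$, for $j\in[n]$, are the \textbf{blocks} of $\Omega$. For a row $y$, let $\widehat{y}$ be the characteristic vector of $\{(j,y_j)\mid j\in[n]\}\subset\Omega$. For $\alpha,\beta,\gamma\in\Z^\Omega$ and a row $x$, define
\[
\alpha(x)=\sum_{j=1}^n\alpha_{(j,x_j)},\qquad
\langle\alpha,\beta\rangle=\sum_{\omega\in\Omega}\alpha_\omega\beta_\omega,\qquad
\langle\alpha,\beta,\gamma\rangle=\sum_{\omega\in\Omega}\alpha_\omega\beta_\omega\gamma_\omega.
\]
We call $\alpha$ \textbf{balanced} if its entries in each block sum to zero.

\begin{lemma}\label{lem:moments}
If $\alpha,\beta,\gamma\in\Z^\Omega$ are balanced, then $\sum_{x\in C}\alpha(x)=0$ and
\[
\sum_{x\in C}\alpha(x)\beta(x)=M\langle\alpha,\beta\rangle,\qquad
\sum_{x\in C}\alpha(x)\beta(x)\gamma(x)=M\langle\alpha,\beta,\gamma\rangle.
\]
\end{lemma}

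\begin{proof}
The last sum expands as
\[
\sum_{j,k,l=1}^n\ \sum_{x\in C}\alpha_{(j,x_j)}\beta_{(k,x_k)}\gamma_{(l,x_l)}.
\]
Unless $j=k=l$, one of the three columns differs from both of the others. Its symbol is then uniformly distributed and independent of the other symbols, so the inner sum vanishes by balance. The terms with $j=k=l$ add up to $M\langle\alpha,\beta,\gamma\rangle$, since every symbol occurs $M$ times in every column. The other two identities follow in the same way.
\end{proof}

\begin{remark}\label{rem:triple}
If $\alpha=\widehat{y}-\widehat{z}$ for rows $y,z$, then $\alpha(x)=\partial(x,z)-\partial(x,y)$. If $\beta$ is supported on one block, then $\beta(x)$ depends only on the contraction, in that column, to which $x$ belongs. For vectors of these two kinds, Lemma~\ref{lem:moments} gives linear relations among the numbers of rows with prescribed distances to given rows and with a prescribed contraction. These are counts of the kind used in \cite[Section~3]{GS}.
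\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:OA}(1)]
Choose rows $y,z$ with $y_1\neq z_1$, and a symbol $c\notin\{y_1,z_1\}$. Let $\alpha=\widehat{y}-\widehat{z}$. Let $\beta$ have the entry $1$ at $(1,y_1)$, the entry $-1$ at $(1,c)$, and zeros elsewhere. Both vectors are balanced, and $\langle\alpha,\alpha,\beta\rangle=\langle\alpha,\beta\rangle=1$. By Lemma~\ref{lem:moments},
\[
\sum_{x\in C}\alpha(x)\bigl(\alpha(x)-2\bigr)\beta(x)=M-2M=-M.
\]
As $C$ is even, each $\alpha(x)$ is even, so $8$ divides $\alpha(x)(\alpha(x)-2)$. Hence $8$ divides $M$.
\end{proof}

\subsection{A self-dual code}
We now regard the vectors $\widehat{y}$ as elements of $\F_2^\Omega$, and let $e_j\in\F_2^\Omega$ be the characteristic vector of the $j$-th block. Define the code
\[
K=\{u\in\F_2^\Omega\mid u\cdot e_j=0\text{ for all }j,\text{ and }u\cdot\widehat{x}\text{ is the same for all }x\in C\}.
\]
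The next lemma is the key step. Note that it makes no assumption on the distances in $C$.

\begin{lemma}\label{lem:key}
If $q$ is even and $M$ is not divisible by $16$, then $K$ is self-orthogonal.
\end{lemma}

\begin{proof}
Let $u,u'\in K$. The word $u$ has an even number of ones in each block. Replacing half of the ones in each block by $-1$, we obtain a balanced vector $\alpha\in\Z^\Omega$ that reduces to $u$ modulo $2$. Let $\beta$ be obtained from $u'$ in the same way. By the definition of $K$, there are $\varepsilon,\eta\in\{0,1\}$ such that
\[
\alpha(x)\equiv\varepsilon\pmod 2,\qquad \beta(x)\equiv\eta\pmod 2\qquad\text{for all }x\in C.
\]
Consider
\[
S=\sum_{x\in C}\bigl(\alpha(x)-\varepsilon\bigr)\bigl(\alpha(x)-\varepsilon-2\bigr)\bigl(\beta(x)-\eta\bigr).
\]
In each term, the first two factors are consecutive even integers and the third is even. Therefore $16$ divides $S$.

On the other hand, the product of the first two factors is
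\[
\alpha(x)^2-2(\varepsilon+1)\alpha(x)+\varepsilon(\varepsilon+2).
\]
Applying Lemma~\ref{lem:moments} and $N=Mq$, we get
\begin{equation}\label{eq:S}
S=M\Bigl(\langle\alpha,\alpha,\beta\rangle-2(\varepsilon+1)\langle\alpha,\beta\rangle-\eta\langle\alpha,\alpha\rangle-\varepsilon(\varepsilon+2)\eta q\Bigr).
\end{equation}
Since $16$ does not divide $M$, the integer in the large parentheses in Eq.~\eqref{eq:S} is even. Its last three terms are even, because $\langle\alpha,\alpha\rangle=\wt(u)$ and $q$ are even. Hence $\langle\alpha,\alpha,\beta\rangle$ is even. This number reduces to $u\cdot u'$ modulo $2$, so $u\cdot u'=0$.
\end{proof}

Lemma~\ref{lem:key} bounds the dimension of $K$ from above. Even distances give the opposite bound. Define
\[
D=\operatorname{span}\bigl(\{\widehat{x}+\widehat{y}\mid x,y\in C\}\cup\{e_j+e_k\mid j,k\in[n]\}\bigr)\subseteq\F_2^\Omega.
\]

\begin{proposition}\label{prop:selfdual}
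Suppose that $C$ is even, $q\equiv 2\pmod 4$, and $N$ is not divisible by $32$. Let $z$ be a row of $C$. Then $K$ is self-dual, $D$ is doubly even of dimension $nq/2-1$, and $D^\perp$ is the disjoint union
\[
D^\perp=D\,\cup\,(D+e_1)\,\cup\,(D+\widehat{z})\,\cup\,(D+\widehat{z}+e_1).
\]
\end{proposition}

\begin{proof}
Since all distances are even and $q$ is even, the following equalities hold in $\F_2$ for all rows $x,y$ and all $j,k\in[n]$:
\begin{equation}\label{eq:products}
\widehat{x}\cdot\widehat{y}=n,\qquad \widehat{x}\cdot e_j=1,\qquad e_j\cdot e_k=0.
\end{equation}
By Eq.~\eqref{eq:products}, the generators of $D$ are pairwise orthogonal. Their weights are $2\partial(x,y)$, $2q$ or $0$, so they are divisible by $4$. Hence $D$ is doubly even. Eq.~\eqref{eq:products} also shows that $D\subseteq K$ and $e_1\in K$. As $\wt(e_1)=q\equiv2\pmod 4$, we have $e_1\notin D$, whence
\begin{equation}\label{eq:lower}
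\dim K\geq\dim D+1.
\end{equation}

A word $u$ lies in $D^\perp$ if and only if $u\cdot e_j$ does not depend on $j$ and $u\cdot\widehat{x}$ does not depend on $x$. Thus $K=\{u\in D^\perp\mid u\cdot e_1=0\}$. By Eq.~\eqref{eq:products}, the word $\widehat{z}$ lies in $D^\perp$ but not in $K$. It follows that $D^\perp=K\cup(K+\widehat{z})$ and
\begin{equation}\label{eq:dim}
\dim D=nq-\dim K-1.
\end{equation}
Eqs.~\eqref{eq:lower} and \eqref{eq:dim} give $\dim K\geq nq/2$.

Our assumptions on $q$ and $N$ imply that $16$ does not divide $M=N/q$. By Lemma~\ref{lem:key}, the code $K$ is self-orthogonal, so $\dim K\leq nq/2$. Therefore $K$ is self-dual and $\dim D=nq/2-1$. In particular, $K=D\cup(D+e_1)$, which gives the stated decomposition of $D^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OA}(2)]
By Eq.~\eqref{eq:wt}, the weight is constant modulo $4$ on each coset of $D$ in $D^\perp$. The four coset representatives in Proposition~\ref{prop:selfdual} have weights $0$, $q$, $n$ and $n+q-2$. Since $q\equiv2\pmod 4$, we obtain
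\[
\sum_{u\in D^\perp}\ii^{\wt(u)}=|D|\,(1-1+\ii^n+\ii^n)=2^{nq/2}\,\ii^{n}.
\]
By Lemma~\ref{lem:gauss}, the same sum equals $(1+\ii)^{nq}=2^{nq/2}\,\ii^{nq/2}$. Hence $nq/2\equiv n\pmod 4$, that is, $n(q-2)\equiv0\pmod 8$.
\end{proof}

\begin{remark}
For even $q$, a tight $\OA(q^3,q+2,q,3)$ is even, since its distances are $q$ and $q+2$ \cite{N}. If $q>2$, then Theorem~\ref{thm:OA}(1) shows that $8$ divides $q^2$. This recovers the known condition $q\equiv0\pmod 4$, see \cite[Corollary~3.5]{GS} and also \cite{BrS}.
\end{remark}

\section{Extremal generalized quadrangles}\label{sect:GQ}

\subsection{The array of a point}
In this section, we prove the main theorem. The following construction is well known, cf.~\cite{Cam}.

\begin{lemma}\label{lem:array}
A generalized quadrangle of order $(q,q^2)$ with $q>1$ gives rise to an $\OA(q^4,q^2+1,q,3)$ in which any two rows are at distance $q^2-q$ or $q^2$.
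\end{lemma}

\begin{proof}
Fix a point $p$, and let $L_1,\ldots,L_n$ be the lines through it, so that $n=q^2+1$. Identify each set $L_j\setminus\{p\}$ with $[q]$. The number of points $y\neq p$ that are not collinear with $p$ is
\[
(q+1)(q^3+1)-1-q(q^2+1)=q^4.
\]
To each such point $y$ assign the row $(y_1,\ldots,y_n)$, where $y_j\in L_j\setminus\{p\}$ is the unique neighbor of $y$ on $L_j$.

Choose points $u_1,u_2,u_3\neq p$ on three distinct lines through $p$. They form a triad, so by Lemma~\ref{lem:triad} they have exactly $q$ common neighbors other than $p$. None of these is collinear with $p$, because the common neighbors of $u_1$ and $u_2$ are pairwise noncollinear. Hence exactly $q$ rows show $u_1,u_2,u_3$ in the three columns, and the array has strength $3$.

The rows of two distinct points $y,y'$ agree in as many columns as there are common neighbors of $p,y,y'$. If $y$ and $y'$ are not collinear, this number is $q+1$ by Lemma~\ref{lem:triad}. If they are collinear, the only common neighbor is the point of the line $yy'$ that is collinear with $p$. So the distance is $n-(q+1)=q^2-q$ or $n-1=q^2$.
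\end{proof}

\begin{theorem}\label{thm:main}
If $q\equiv 6\pmod 8$, then there is no generalized quadrangle of order $(q,q^2)$ or $(q^2,q)$.
\end{theorem}

\begin{proof}
By duality, it suffices to consider the order $(q,q^2)$. Suppose that such a quadrangle exists. Since $q$ is even, the array of Lemma~\ref{lem:array} is even. Since $q\equiv2\pmod 4$, its number of rows $N=q^4$ is not divisible by $32$. Theorem~\ref{thm:OA}(2) now gives
\[
(q^2+1)(q-2)\equiv0\pmod 8.
\]
But $q^2+1$ is odd and $q-2\equiv4\pmod 8$, a contradiction.
\end{proof}

\subsection{Application: graphs, spherical codes and arrays}
Set
\begin{equation}\label{eq:vd}
v=(q+1)(q^3+1),\qquad d=q(q^2-q+1).
\end{equation}
The collinearity graph of a quadrangle of order $(q,q^2)$ is strongly regular on $v$ vertices. Its eigenspace of dimension $d$ yields a spherical code that attains the Levenshtein bound \cite{L}. For prime powers $q$, these codes appear among the sharp configurations of Cohn and Kumar \cite{CK}.

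\begin{corollary}\label{cor:graphs}
Let $q\equiv6\pmod 8$, and let $v,d$ be as in Eq.~\eqref{eq:vd}. None of the following exists:
\begin{enumerate}
\item a strongly regular graph with parameters $(v,\,q(q^2+1),\,q-1,\,q^2+1)$;
\item a set of $v$ unit vectors in $\R^d$ with pairwise inner products at most $1/q^2$;
\item an $\OA(q^4,q^2+1,q,3)$ with distances $q^2-q$ and $q^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:geometric} below, each of (1) and (2) would give a quadrangle of order $(q,q^2)$. An array as in (3) is excluded in the proof of Theorem~\ref{thm:main}.
\end{proof}

The first cases are listed in Table~\ref{table:excluded}. The array in its first row is the undecided entry of \cite[Table~1]{GS} mentioned in the introduction.

\begin{table}[ht]
\centering
{\small
\begin{tabular}{cccc}
\hline
Quadrangle & Strongly regular graph & $d$ & $(N,n,q)$\\
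\hline\hline
$(6,36)$ & $(1519,222,5,37)$ & $186$ & $(1296,37,6)$\\
$(14,196)$ & $(41175,2758,13,197)$ & $2562$ & $(38416,197,14)$\\
$(22,484)$ & $(244927,10670,21,485)$ & $10186$ & $(234256,485,22)$\\
$(30,900)$ & $(837031,27030,29,901)$ & $26130$ & $(810000,901,30)$\\
\hline
\end{tabular}}
\caption{Parameters ruled out by Theorem~\ref{thm:main} and Corollary~\ref{cor:graphs}.}
\label{table:excluded}
\end{table}

\begin{remark}
We do not decide whether $q$ must be a prime power. If $q$ is odd or divisible by $4$, then Lemma~\ref{lem:key} does not apply to the array of a point. If $q\equiv2\pmod 8$, then Proposition~\ref{prop:selfdual} attaches a self-dual code of length $q(q^2+1)$ to every point, but the Gauss sum gives no contradiction; indeed, the order $(2,4)$ occurs. The first extremal order left open is $(10,100)$.

We also do not exclude a strongly regular graph with parameters $(1296,185,4,30)$. The first array in Table~\ref{table:excluded} would carry such a graph, but our proof uses the columns of the array.
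\end{remark}

\appendix

\section{From graphs and spherical codes to quadrangles}

The following statement is known. The case of graphs is due to Cameron, Goethals and Seidel \cite{CGS}, and the case of spherical codes reduces to it by the equality conditions in the Levenshtein bound \cite{L}. We give a direct proof for completeness.

\begin{proposition}\label{prop:geometric}
Let $q\geq3$ be an integer. If a graph as in Corollary~$\ref{cor:graphs}(1)$ or a set of vectors as in Corollary~$\ref{cor:graphs}(2)$ exists, then there is a generalized quadrangle of order $(q,q^2)$.
\end{proposition}

\begin{proof}
We first show that in both cases there is a set $X$ of $v$ vectors in $\R^d$ such that
\begin{equation}\label{eq:config}
x\cdot x=q^2,\qquad x\cdot y\in\{-q,1\}\ \text{ for }x\neq y,\qquad \sum_{x\in X}x=0.
\end{equation}

The graph has the eigenvalue $-q^2-1$ with multiplicity $d$. Project the standard basis onto this eigenspace, see \cite[Chapter~1]{BM}. The resulting vectors have equal length and sum zero. Their cosine is $-1/q$ for adjacent vertices and $1/q^2$ for nonadjacent ones. After scaling, they satisfy Eq.~\eqref{eq:config}.

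For a set of unit vectors as in Corollary~\ref{cor:graphs}(2), consider the polynomial
\[
f(\xi)=\Bigl(\xi+\frac1q\Bigr)^2\Bigl(\xi-\frac1{q^2}\Bigr)
=\xi^3+\frac{2q-1}{q^2}\,\xi^2+\frac{q-2}{q^3}\,\xi-\frac1{q^4}.
\]
We have $f(x\cdot y)\leq0$ for $x\neq y$. Summing over all ordered pairs of vectors, we also have $\sum (x\cdot y)^3\geq0$, $\sum(x\cdot y)^2\geq v^2/d$ and $\sum x\cdot y\geq0$. Therefore
\[
vf(1)\geq\sum_{x,y}f(x\cdot y)\geq v^2\Bigl(\frac{2q-1}{q^2d}-\frac1{q^4}\Bigr)=vf(1).
\]
Equality holds throughout. Hence $f(x\cdot y)=0$ for $x\neq y$, and the vectors sum to zero because $q>2$. Multiplying them by $q$ gives Eq.~\eqref{eq:config}.

Now call $x,y\in X$ adjacent if $x\cdot y=-q$. Taking the product of $x$ with the sum of all vectors shows that $x$ has $q(q^2+1)$ neighbors. Let $B$ be the adjacency matrix of the graph induced on them. As $y$ runs through these neighbors, the vectors $y+x/q$ are orthogonal to $x$ and have the Gram matrix $(q+1)\bigl((q-1)I-B\bigr)$. This matrix is positive semidefinite, of rank at most $d-1=(q-1)(q^2+1)$. So $q-1$ is the largest eigenvalue of $B$, with multiplicity at least $q^2+1$.

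By the Perron--Frobenius theorem, at least $q^2+1$ connected components of the induced graph have largest eigenvalue $q-1$. Such a component has at least $q$ vertices, with equality only if it is complete. Thus the induced graph is a disjoint union of $q^2+1$ cliques of size $q$. Consequently, every edge lies in a unique maximal clique, all maximal cliques have size $q+1$, and every vertex lies in $q^2+1$ of them. Take these cliques as lines.

The sum of the vectors of a line has squared length $(q+1)(q^2-q\cdot q)=0$. If a vector outside the line has $m$ neighbors on it, then its product with this sum is $-qm+(q+1-m)=0$, so $m=1$. Hence we have a generalized quadrangle of order $(q,q^2)$.
\end{proof}

\end{document}
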